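\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{teo}{Theorem}[section]
\newtheorem{Corollary}[teo]{Corollary}
\newtheorem{Lemma}[teo]{Lemma}
\newtheorem{Theorem}[teo]{Theorem}
\newtheorem{Proposition}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}

\begin{document}

\title[The contact line in anisotropic elasticity]{Regularity of the contact line in the Signorini problem for anisotropic elastic bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the frictionless contact between a rigid obstacle and a three dimensional linearly elastic body of arbitrary smooth shape, made of an arbitrary smooth anisotropic material. We prove that the contact line is a $C^\infty$ curve near every nondegenerate point at which the contact set is asymptotic in measure to a half-plane. When the contact stiffness is strictly convex, which covers all isotropic and all weakly anisotropic bodies, the second condition is automatic and the displacement has the optimal regularity $C^{1,1/2}$. The proofs combine blow-up arguments with a Liouville type theorem that needs no maximum principle.
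\end{abstract}

\section{Introduction}
Given a bounded smooth domain $D\subset\R^3$ with outer normal $N$ and a relatively open set $S\subset\partial D$, let $\bu\in H^1(D;\R^3)$ be a weak solution of the Signorini problem
\begin{equation}\label{sig}
\begin{cases}
-\mathrm{div}\,\sigma=\mathbf f,\qquad \sigma=\mathbb C(x)e(\bu) &\text{in } D\\
\sigma N=-\lambda N &\text{on } S\\
u:=\psi-\bu\cdot N\geq0,\qquad \lambda\geq0,\qquad u\lambda=0 &\text{on } S.
\end{cases}
\end{equation}
Here $e(\bu)$ is the symmetric gradient, and the elasticity tensor $\mathbb C(x)$ is a symmetric positive definite map on symmetric matrices. The data $\mathbb C,\mathbf f,\psi$ are smooth up to the boundary, and nothing is prescribed on $\partial D\setminus S$. We call $u$ the gap, $\lambda$ the pressure, $\Lambda=\{u=0\}$ the contact set and $\Gamma=S\cap\partial\{u>0\}$ the contact line. Our concern is the regularity of $\bu$ and of $\Gamma$.

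Existence goes back to Fichera \cite{Fic}. Kinderlehrer \cite{Kin} proved $H^2$ regularity, and Schumann \cite{Sch} proved $C^{1,\alpha}$ regularity for the Lam\'e system. The sharp results concern a homogeneous isotropic body with flat boundary. In that setting Andersson \cite{And} obtained $\bu\in C^{1,1/2}$ and the $C^{1,\alpha}$ regularity of the regular part of $\Gamma$. R\"uland and Shi \cite{RS} then reduced the problem exactly to the obstacle problem for $\sqrt{-\Delta}$, so that the scalar theory \cite{AC,ACS,DS,KPS} applies and gives smoothness. That theory has been extended to second order operators with variable coefficients \cite{KRS} and to stable integro-differential operators \cite{CRS,AR,FRS}, always within classes that obey a maximum principle. To our knowledge, the regularity of the contact line has remained open for bodies of general shape and for general anisotropic materials, where the exact reduction of \cite{RS} is lost.

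We approach this problem with the scheme used by Vita \cite{Vit} for boundary Schauder estimates with variable exponent (see also \cite{Sim}). There one regularizes so that the relevant seminorm is finite, shows that it stays bounded by blowing up and invoking a Liouville theorem for the frozen problem in a half-space, and reaches higher orders by tangential differentiation. The scheme is suited to \eqref{sig} because it compares no solutions pointwise. We use it once to improve the flatness of $\Gamma$, and once more to estimate the derivatives of the level curves of $u$.

\subsection{The contact stiffness}
For $z\in S$ and a nonzero tangential frequency $\xi$, let $t\geq0$ be the depth in the tangent half-space, and set
\begin{equation}\label{stiff}
m(z,\xi)=\min\Big\{\int_0^\infty\mathbb C(z)e(\mathbf w):\overline{e(\mathbf w)}\,dt\ :\ \mathbf w=e^{i\xi\cdot x}\mathbf a(t),\ \mathbf a\in H^1,\ \mathbf a(0)\cdot N=1\Big\}.
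\end{equation}
This quantity is classical in contact mechanics \cite{Wil,Tan}. It is positive, even and homogeneous of degree one in $\xi$, and it depends smoothly on $\xi\neq0$ and on $\mathbb C(z)$. For an isotropic material with Young modulus $E$ and Poisson ratio $\nu_0$, it equals $E|\xi|/(2(1-\nu_0^2))$.

Let $\tilde m$ be the restriction of $m(z,\cdot)$ to the unit circle. The multiplier $L_z=m(z,D)$ has the form
\[
L_zw(x)=\mathrm{p.v.}\int_{\R^2}(w(x)-w(x+y))K(y)\,dy,
\]
where $|y|^3K(y)$ is a positive multiple of $\tilde m+\tilde m''$, evaluated in the direction orthogonal to $y$. We say that the stiffness is \emph{strictly convex} at $z$ if $\tilde m+\tilde m''>0$. This is an open condition on $\mathbb C(z)$, and it holds for isotropic tensors.

In general $K$ changes sign. Take the energy $\varepsilon(e_{11}^2+e_{22}^2)+e_{12}^2+e_{13}^2+e_{23}^2+e_{33}^2$ in $\{x_3>0\}$. Competitors $\mathbf a=(T\phi(t/T),0,i\phi'(t/T))$ with $T=\varepsilon^{-1/4}$ show that $m(1,0)=m(0,1)\leq C\varepsilon^{1/4}$. For $\xi=(1,1)$ and $b=a_1+a_2$, the energy controls $\int|b|^2+|b'+2ia_3|^2+|a_3'|^2$, so $m(1,1)\geq c$. Hence $m$ is not convex for small $\varepsilon$.

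\subsection{Structure of the paper and main results}
We work in a chart of $S$. A point $z\in\Gamma$ is \emph{nondegenerate} if
\begin{equation}\label{nondeg}
\limsup_{r\to0}r^{-\kappa}\sup_{B_r(z)}u=+\infty\qquad\text{for some }\kappa<2.
\end{equation}
The contact set is \emph{asymptotically a half-plane} at $z$ if
\begin{equation}\label{half}
\lim_{r\to0}r^{-2}\inf_H|(\Lambda\triangle H)\cap B_r(z)|=0,
\end{equation}
where $H$ ranges over the half-planes with $z\in\partial H$.

In Section \ref{sec2} we rewrite \eqref{sig} as a scalar problem on $S$ and prove that $\Gamma$ is $C^{1,\alpha}$ near such points. In Section \ref{sec3} we pass from $C^{1,\alpha}$ to $C^\infty$. The outcome, for an arbitrary material, is the following.

\begin{Theorem}\label{teo1}
Let $\bu$ solve \eqref{sig}, and let $z\in\Gamma$ satisfy \eqref{nondeg} and \eqref{half}. Then, in a neighborhood of $z$, the contact line is a $C^\infty$ curve, $u$ is comparable to $\mathrm{dist}(\cdot,\Lambda)^{3/2}$, and $\bu$ is $C^{1,1/2}$ up to the boundary.
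\end{Theorem}

Under strict convexity no geometric assumption is needed.

\begin{Theorem}\label{teo2}
Let $\bu$ solve \eqref{sig}, and let the stiffness be strictly convex at every point of $S$. Then $\bu\in C^{1,1/2}_\loc(D\cup S)$. Moreover, at every $z\in\Gamma$,
\begin{itemize}
\item[i)] either the conclusion of Theorem \ref{teo1} holds,
\item[ii)] or $\sup_{B_r(z)}u\leq C_\epsilon r^{2-\epsilon}$ for every $\epsilon>0$.
\end{itemize}
\end{Theorem}

\begin{Corollary}
The conclusions of Theorem \ref{teo2} hold for every smooth isotropic body, homogeneous or not. They also hold whenever $\mathbb C$ is sufficiently close, uniformly on $S$, to a given smooth field of isotropic tensors.
\end{Corollary}

\begin{remark}
Condition \eqref{half} holds at every point of the reduced boundary of $\Lambda$, and wherever $\Lambda$ is a $C^1$ domain. The exponent $1/2$ is optimal, because of the behaviour of $u$ in Theorem \ref{teo1}. When the stiffness is not strictly convex, we do not know whether \eqref{nondeg} implies \eqref{half}, nor whether $\bu$ is $C^{1,1/2}$ everywhere. We do not study the points in ii).
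\end{remark}

Besides \cite{Vit}, we borrow the following ideas. The reduction to the boundary is in \cite{Sch}, and linearization around half-plane solutions by energy methods is in \cite{And}. The suprema over scales follow \cite{Ser}, and Lemma \ref{convex} uses an integral version of the Bernstein technique of \cite{AC,FRW}. Quotients of derivatives of $u$ are studied in \cite{DS,AR}, and differentiating along level curves is a form of the hodograph method of \cite{KN}.

\section{Uniform estimates for rescaled problems and flatness of the contact line}\label{sec2}
In this section we reduce \eqref{sig} to the boundary and classify the solutions of the linearized problem in a half-plane. We then improve the flatness of $\Gamma$ by a blow-up argument.

\subsection{A scalar problem on the boundary}
We denote by $\Psi^n$ the pseudodifferential operators on $\R^2$ with symbol in $S^n_{1,0}$, uniformly in $x$, and with kernel supported in $\{|x-y|\leq1\}$.

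The traction problem is elliptic by Korn's inequality. Up to a smoothing operator, its Neumann-to-Dirichlet map is therefore a classical pseudodifferential operator of order $-1$, whose principal symbol is given by the frozen half-space problem \cite[Chapter XX]{Hor}. By \eqref{stiff}, the normal-normal entry of this symbol is $1/m$. So locally $u=G\lambda$ plus a smooth function, where $G$ is elliptic with principal symbol $1/m$. We apply a parametrix of $G$, pass to a chart and cut off $u$. This gives
\begin{equation}\label{obs}
u\geq0,\qquad \lambda=Pu-f\geq0,\qquad u\lambda=0\qquad\text{in }B_1\subset\R^2.
\end{equation}
Here $u$ has compact support, $f$ is smooth, and $P\in\Psi^1$ is real and classical with principal symbol $m$. If $u\in C^{1,1/2}$ near a point, then $\lambda\in C^{1/2}$ there, and $\bu\in C^{1,1/2}$ by Schauder theory for the traction problem. Hence it is enough to study \eqref{obs}.

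By \eqref{obs}, the product of $u(\cdot+h)-u$ and $\lambda(\cdot+h)-\lambda$ is nonpositive. Together with G\aa rding's inequality, this gives the classical regularity $u\in H^{3/2}$, $\lambda\in H^{1/2}_\loc$ (cf.\ \cite{Kin}). Letting $h\to0$ we also get
\begin{equation}\label{mono}
(\partial_j\lambda,\eta^2\partial_ju)\leq0\qquad\text{for }\eta\in C_c^\infty(B_1),\ j=1,2.
\end{equation}
In particular $u$ is continuous, and $\nabla u=0$ a.e.\ in $\{\lambda>0\}$. Using a parametrix of the Laplacian, we can write
\begin{equation}\label{comm}
[\partial_j,P]=T_{j1}\partial_1+T_{j2}\partial_2+\text{smoothing},\qquad T_{ji}\in\Psi^0.
\end{equation}
Thus, with $\mathbf T=(T_{ji})$ and a smooth $\phi$,
\begin{equation}\label{grad}
(P+\mathbf T)\nabla u=\nabla\lambda+\phi\qquad\text{in }B_1.
\end{equation}

For $T\in\Psi^n$, $n\geq0$, and $r\leq1$, define $T_{z,r}[w(z+r\cdot)]=r^n(Tw)(z+r\cdot)$. Cutting the kernel at distance one gives
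\begin{equation}\label{split}
T_{z,r}=T'+T''.
\end{equation}
The operators $T'$ stay in a bounded subset of $\Psi^n$. The kernel of $T''$ is smooth and supported in $\{|x-y|\leq1/r\}$, and each of its derivatives is bounded by $C(1+|x-y|)^{-2-n}$. The operators $P'$ are uniformly elliptic. Finally, Taylor's formula for $m(\cdot,\xi)$ gives
\begin{equation}\label{freeze}
P=L_z+\sum_{j=1}^2(x_j-z_j)P_j+P_0+Q,
\end{equation}
where $P_1,P_2\in\Psi^1$, $P_0\in\Psi^0$ and $Q$ has a bounded kernel, all uniformly in $z$.

\subsection{A Liouville type theorem}
We write $\av{w}_{z,r}=(|B_r|^{-1}\int_{B_r(z)}|w|^2)^{1/2}$. Let $L=m(D)$, with $m$ positive, even, homogeneous of degree one and smooth away from the origin. The kernel of $\nabla L$ decays like $|x|^{-4}$, so $\nabla L$ acts on functions of subquadratic growth. The \emph{half-plane solutions} and their pressures are
\[
p=c(x\cdot\nu-\tau)_+^{3/2},\qquad\lambda_p=\tfrac32c\,m(\nu)(x\cdot\nu-\tau)_-^{1/2},\qquad c>0,\ |\nu|=1.
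\]
They satisfy $L\nabla p=\nabla\lambda_p$, because $L$ acts as $m(\nu)|D|$ on functions of $x\cdot\nu$.

\begin{Lemma}\label{liou}
Let $w\in L^2_\loc(\R^2)$ satisfy $\av{w}_{0,R}\leq CR^\kappa$ for $R\geq1$, with $\kappa<2$. If $w=0$ in $\{x\cdot\nu<0\}$ and $\nabla Lw=0$ in $\{x\cdot\nu>0\}$, then
\[
w=(a_0+a\cdot x)(x\cdot\nu)_+^{1/2}
\]
for some $a_0\in\R$, $a\in\R^2$. If $\kappa<3/2$, then $a=0$.
\end{Lemma}
\proof
We may take $\nu=e_2$ and $m(e_2)=1$.

\noindent{\bf Step 1: the tangential variable.} We use the Wiener--Hopf factorization \cite{Esk}. Since $m$ is even, $b=\log(m/|\xi|)$ is $O(1/|\xi_2|)$ as $\xi_2\to\pm\infty$. Hence $b$ and its $\xi_1$-derivatives belong to every $H^k(\R_{\xi_2})$, locally uniformly in $\xi_1\neq0$. Write $b=b_++b_-$, where the inverse Fourier transform of $b_\pm$ in $\xi_2$ is supported in $\{\pm x_2\geq0\}$, and set $m_\pm=(|\xi_1|\pm i\xi_2)^{1/2}e^{b_\pm}$. Then $m=m_+m_-$. Locally uniformly in $\xi_1\neq0$, all derivatives of $m_\pm$ are $O((1+|\xi_2|)^{1/2})$, and those of $1/m_\pm$ are bounded. By the Paley--Wiener theorem, $m_\pm(D)$ and its inverse preserve supports in $\{\pm x_2\geq0\}$.

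Let $\hat\phi\in C_c^\infty(\R\setminus\{0\})$, and let $w_\phi$ be the convolution of $w$ with $\phi$ in $x_1$. Since $\phi$ is the derivative of a function of the same kind, $Lw_\phi=0$ in $\{x_2>0\}$. Therefore $m_+(D)w_\phi=m_-(D)^{-1}Lw_\phi$ is supported in the line $\{x_2=0\}$. It also belongs to $H^{-1/2}_\loc$, because $w_\phi$ lies in a polynomially weighted $L^2$ space. So it vanishes, and $w_\phi=0$. It follows that $w$ is a polynomial in $x_1$, and the growth bound gives $w=w_0(x_2)+x_1w_1(x_2)$.

\noindent{\bf Step 2: the normal variable.} Suppose first that $w=w(x_2)$. The function
\[
F(\zeta)=\frac{(\zeta+1)^2}{\pi}\int_0^\infty\frac{w(t)\,dt}{(t+1)^2(t-\zeta)}
\]
is holomorphic off $[0,\infty)$ and real on the negative axis. The equation says that the real part of its boundary values on $(0,\infty)$ is affine. After subtracting this affine function, the boundary values there are $\pm iw$, and they are attained in $L^2_\loc(\R)$. So $F^2$ has no jump across $\R$. It is entire with polynomial growth, hence a polynomial.

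The zeros of $F^2$ off $[0,\infty)$ have even order. Moreover $F^2\leq0$ on the positive axis and $F^2\geq0$ on the negative one. Thus $F$ is $\sqrt{-\zeta}$ times a polynomial, and by the growth bound $w=(a_0+a_2x_2)(x_2)_+^{1/2}$.

In general this applies to $w_1=w(\cdot+e_1)-w$, and the growth of $w$ forces $w_1=a_1(x_2)_+^{1/2}$. The function $x_1(x_2)_+^{1/2}$ satisfies the hypotheses, being a multiple of the derivative of $(x\cdot\nu)_+^{3/2}$ in $\nu$. Hence so does $w_0$, and the claim follows.
\endproof

\subsection{A family of rescaled problems}
Fix $\theta\in(1/2,1)$. All centres below lie in a fixed compact subset of $B_1$. Constants may depend on this set and on $\theta,P,f,u$. Set
\[
[w]^\kappa_{z,r}=\sup_{R\geq r}(r/R)^\kappa\av{w}_{z,R},\qquad A_r(z)=\max\{[\nabla u]^\theta_{z,r},\,r^\theta\}.
\]
Then $A_r(z)$ is continuous in $(z,r)$, and $r^{-\theta}A_r(z)$ is nonincreasing in $r$. We will often use the following observation. If $[w_k]^\kappa_{0,1}\leq C_1$, $w_k\to w$ in $L^2_\loc$, $y_k\to y$ and $\varrho\leq1$, then
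\begin{equation}\label{limsup}
\limsup_k\,[w_k]^\kappa_{y_k,\varrho}\leq\max\Big\{\sup_{\varrho\leq R\leq1}(\varrho/R)^\kappa\av{w}_{y,R},\ (1+|y|)^{1+\kappa}C_1\varrho^\kappa\Big\}.
\end{equation}
Given $a\geq A_r(z)$, we define
\begin{equation}\label{resc}
u_r(x)=\frac{u(z+rx)}{ra},\qquad\lambda_r(x)=\frac{\lambda(z+rx)}{a}.
\end{equation}

\begin{Lemma}\label{bounds}
Let $R\geq1$, let $r$ be small depending on $R$, and let $\bar\lambda_r$ be the mean of $\lambda_r$ on $B_1$. Then
\begin{gather}
\|\nabla u_r\|_{H^{1/2}(B_R)}+\|\lambda_r-\bar\lambda_r\|_{H^{1/2}(B_R)}\leq C_R,\label{cacc}\\
\|L_z\nabla u_r-\nabla\lambda_r\|_{H^{-1/2}(B_R)}\leq C_Rr^{1-\theta}.\label{err}
\end{gather}
If $u>0$ in $B_r(z)$, then $|\nabla^{l+1}u(z)|\leq C_lr^{-l}A_r(z)$ for every $l\geq0$.
\end{Lemma}
\proof
We have $\av{\nabla u_r}_{0,R}\leq R^\theta$ for $R\geq1$. By \eqref{split}, a rescaled operator of order zero maps $\nabla u_r$ to a function with $L^2(B_R)$ norm at most $C_Rr^{-\theta}$. Since $a\geq r^\theta$, equation \eqref{grad} becomes
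\[
P_{z,r}\nabla u_r=\nabla\lambda_r+h,\qquad\|h\|_{L^2(B_R)}\leq C_Rr^{1-\theta}.
\]
The term $P''\nabla u_r$ is locally bounded, because $\theta<1$. We test the $j$-th equation with $\eta^2\partial_ju_r$. By \eqref{mono}, the $L^2$ boundedness of $[P',\eta]$ and G\aa rding's inequality, $\nabla u_r$ is bounded in $H^{1/2}(B_R)$. Then $\nabla\lambda_r$ is bounded in $H^{-1/2}(B_R)$, which gives \eqref{cacc}.

Estimate \eqref{err} follows from \eqref{freeze}, since after rescaling each error term carries a factor $r$. The last claim is interior regularity for the uniformly elliptic systems $P'+r\mathbf T'$.
\endproof

Since $H^{3/2}\subset C^{1/2}$ in the plane, \eqref{cacc} gives
\begin{equation}\label{sup}
\sup_{B_r(z)}u\leq CrA_r(z)\qquad\text{for }z\in\Gamma.
\end{equation}
The next lemma replaces the barrier arguments of the scalar theory.

\begin{Lemma}\label{contact}
There is $\epsilon>0$ with the following property. If $r$ is small and the mean $\ell_r$ of $\lambda$ on $B_r(z)$ satisfies $A_r(z)<\epsilon\ell_r$, then $u=0$ near $z$.
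\end{Lemma}
\proof
By \eqref{cacc}, $\av{\lambda-\ell_r}_{z,r}\leq CA_r$, so $\{\lambda=0\}$ has density at most $C\epsilon^2$ in $B_r(z)$. Outside this set $\nabla u=0$ a.e. H\"older's inequality, the embedding $H^{1/2}\subset L^4$ and \eqref{cacc} then give $\av{\nabla u}_{z,r}\leq C\epsilon^{1/2}A_r$. For small $\epsilon$ it follows that
\[
A_{r/2}=2^{-\theta}A_r,\qquad\ell_{r/2}\geq\ell_r-CA_r\geq2^{-\theta}\ell_r.
\]
So the hypothesis holds at every radius $2^{-j}r$, and $\lambda$ does not vanish identically in any neighborhood of $z$. Hence $u(z)=0$. The hypothesis is open in $z$, and the claim follows.
\endproof

\begin{Lemma}\label{comp}
Let $z_k\in\Gamma$, $z_k\to z$, $r_k\to0$ and $a_k\geq A_{r_k}(z_k)$, and let $u_k,\lambda_k$ be the rescalings \eqref{resc}. Along a subsequence, $u_k\to u_\infty$ locally uniformly and in $H^1_\loc$, and $\lambda_k\to\lambda_\infty$ in $L^2_\loc$. The limits satisfy
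\begin{equation}\label{entire}
u_\infty\geq0,\qquad\lambda_\infty\geq0,\qquad u_\infty\lambda_\infty=0,\qquad L_z\nabla u_\infty=\nabla\lambda_\infty\qquad\text{in }\R^2,
\end{equation}
and $\av{\nabla u_\infty}_{0,R}+R^{-1/2}[\nabla u_\infty]_{H^{1/2}(B_R)}\leq CR^\theta$ for $R\geq1$.

If $u_\infty$ is a half-plane solution, then $\tau=0$. In that case, for large $k$, we have $u_k>0$ on any given compact subset of $\{x\cdot\nu>0\}$ and $u_k=0$ on any given compact subset of $\{x\cdot\nu<0\}$.
\end{Lemma}
\proof
We have $u_k(0)=0$, and $\bar\lambda_k\leq1/\epsilon$ by Lemma \ref{contact}. So the first part follows from Lemma \ref{bounds}, which we also apply at the scales $Rr_k$.

Suppose $u_\infty=p$ is a half-plane solution. Then $\lambda_\infty=\lambda_p$ by \eqref{entire}. Positivity of $u_k$ on compact subsets of $\{x\cdot\nu>\tau\}$ follows from uniform convergence. Let $y$ range over a compact subset of $\{x\cdot\nu<\tau\}$, and let $\varrho$ be small. By \eqref{limsup},
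\[
A_{\varrho r_k}(z_k+r_ky)/a_k\leq C\varrho^\theta+o(1),
\]
while the mean of $\lambda_k$ on $B_\varrho(y)$ is bounded below independently of $\varrho$. Lemma \ref{contact} gives $u_k(y)=0$. Finally $\tau=0$, because $0\in\partial\{u_k>0\}$.
\endproof

\subsection{The improvement of flatness}
Let $z\in\Gamma$ and $p=c((x-z)\cdot\nu-\tau)_+^{3/2}$. We say that $u$ is \emph{$\delta$-flat at $(z,r)$ with profile $p$} if
\[
|\tau|\leq\frac r2,\qquad A_r(z)\leq cr^{1/2},\qquad[u-p]^{1+\theta}_{z,r}\leq\delta cr^{3/2},\qquad r^{\frac{1-\theta}2}\leq\delta.
\]
The second condition leaves some room, since $\av{\nabla p}_{z,r}=\sqrt{3/(2\pi)}\,cr^{1/2}$ when $\tau=0$.

\begin{Proposition}\label{prop1}
There are $\rho\in(0,1/2)$, $\delta_0>0$ and $C_0$ with the following property. If $\delta\leq\delta_0$ and $u$ is $\delta$-flat at $(z,r)$ with profile $p$, then $u$ is $\delta/2$-flat at $(z,\rho r)$ with a profile $p'$ such that
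\[
|c'/c-1|+|\nu'-\nu|+|\tau'-\tau|/r\leq C_0\delta.
\]
\end{Proposition}
\proof
{\bf Step 1: a contradicting sequence.} The constants $\rho$ and $C_0$ are chosen in Step 4, independently of the sequence. Suppose that the claim fails for some $z_k\to z$, $r_k$, $p_k$ and $\delta_k\to0$. Then $r_k\to0$. We rescale with $a_k=c_kr_k^{1/2}$, and still write $p_k$ for the rescaled profiles. Along a subsequence, $u_k$ and $p_k$ converge to the same half-plane solution. By Lemma \ref{comp} it is $(x\cdot\nu)_+^{3/2}$.

\noindent{\bf Step 2: the normalized differences.} Let $L_k=L_{z_k}$, and set
\[
w_k=\frac{u_k-p_k}{\delta_k},\qquad\mu_k=\frac{\lambda_k-\lambda_{p_k}}{\delta_k}.
\]
Then $[w_k]^{1+\theta}_{0,1}\leq1$, and $\delta_k^2w_k\mu_k=-u_k\lambda_{p_k}-p_k\lambda_k\leq0$. By Lemma \ref{comp}, $w_k$ eventually vanishes on compact subsets of $\{x\cdot\nu<0\}$, and $\mu_k$ eventually vanishes on compact subsets of $\{x\cdot\nu>0\}$. Since $r_k^{1-\theta}\leq\delta_k^2$, estimate \eqref{err} gives
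\begin{equation}\label{lin}
\nabla L_kw_k-\nabla\mu_k\to0\qquad\text{in }H^{-1/2}_\loc.
\end{equation}

\noindent{\bf Step 3: compactness.} Fix $R\geq1$ and $\zeta\in C_c^\infty(B_{4R})$ with $\zeta=1$ in $B_{3R}$. By the growth of $w_k$, the functions $\nabla L_k((1-\zeta)w_k)$ are bounded in $B_{2R}$. Hence \eqref{lin} gives
\[
L_k(\zeta w_k)=\mu_k+\gamma_k+h_k\qquad\text{in }B_{2R},
\]
where $\gamma_k\in\R$ and $h_k$ is bounded in $L^2(B_{2R})$. Testing with a fixed bump function supported in $B_1\cap\{x\cdot\nu>0\}$ shows that $\gamma_k$ is bounded. Now we test with $\eta^2w_k$, where $\eta\in C_c^\infty(B_{2R})$. Since $w_k\mu_k\leq0$ and $[L_k,\eta]$ is bounded on $L^2$, the functions $\eta w_k$ are bounded in $H^{1/2}$. So, along a subsequence, $w_k\to w$ in $L^2_\loc$.

\noindent{\bf Step 4: the limit and the Liouville theorem.} By Step 2 and Lemma \ref{liou}, $w=(a_0+a\cdot x)(x\cdot\nu)_+^{1/2}$, where $|a_0|+|a|$ is bounded by an absolute constant. Such functions are exactly the derivatives of $c(x\cdot\nu-\tau)_+^{3/2}$ in $(c,\nu,\tau)$. So there are profiles $p_k'$, whose parameters differ from those of $p_k$ by at most $C_0\delta_k$, such that
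\[
(p_k'-p_k)/\delta_k\to w\ \text{ locally uniformly},\qquad|p_k'-p_k|\leq C\delta_k(1+|x|)^{3/2},
\]
with absolute constants. By \eqref{limsup},
\[
[u_k-p_k']^{1+\theta}_{0,\rho}\leq(C\rho^{1+\theta}+o(1))\delta_k,\qquad \frac{A_{\rho r_k}(z_k)}{a_k}\leq\max\Big\{\sqrt{\tfrac{3}{2\pi}}\,\rho^{1/2},\rho^\theta\Big\}+o(1).
\]
Choose $\rho$ so that $C\rho^{\theta-1/2}\leq1/4$ and $\rho^{(1-\theta)/2}\leq1/2$. The amplitude of $p_k'$ tends to $1$ and its offset tends to $0$. Hence $u$ is $\delta_k/2$-flat at $(z_k,\rho r_k)$ for large $k$, a contradiction.
\endproof

\begin{Proposition}\label{prop2}
In Lemma \ref{comp}, suppose that $u_\infty$ is a half-plane solution. Then, for large $k$,
\begin{equation}\label{growth}
A_s(z_k)\leq Ca_k(s/r_k)^{1/2}\qquad\text{for }0<s\leq r_k,
\end{equation}
with $C$ independent of $k$. Moreover, near $z_k$ and after a rotation, $\{u>0\}=\{x_2>g(x_1)\}$ with $g\in C^{1,\alpha}$ for some $\alpha>0$. Setting $d=x_2-g(x_1)$, in this set we have
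\begin{equation}\label{start}
|\nabla^lu|\leq C_ld^{3/2-l}\ \text{ for all }l,\qquad d^{-1/2}\partial_2u\ \text{ is continuous and positive up to }\Gamma.
\end{equation}
\end{Proposition}
\proof
By Lemma \ref{comp}, the rescaled points of $\Gamma\cap B_{r_k}(z_k)$ approach the line $\{x\cdot\nu=0\}$. We apply \eqref{limsup} to $\nabla u_k$ with $\kappa=\theta$, and to $u_k-u_\infty$ with $\kappa=1+\theta$, which is allowed by \eqref{sup}. Since $\theta>1/2$, there is $\varrho>0$ such that, for large $k$, $u$ is $\delta_0$-flat at $(z,\varrho r_k)$ for every $z\in\Gamma\cap B_{r_k}(z_k)$. The profile is $u_\infty$, scaled back.

We may assume $C_0\delta_0\leq1/4$. Iterating Proposition \ref{prop1} gives profiles whose parameters converge geometrically, with offsets tending to zero. The limit is $p_z=c(z)((x-z)\cdot\nu(z))_+^{3/2}$, with $c(z)$ comparable to $a_kr_k^{-1/2}$. If $\rho^\alpha=1/2$, then for $s\leq r_k$
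\begin{equation}\label{exp}
A_s(z)\leq Cc(z)s^{1/2},\qquad\av{u-p_z}_{z,s}\leq Cc(z)s^{3/2}(s/r_k)^\alpha.
\end{equation}
This proves \eqref{growth}.

Now fix $k$, and rotate so that $\nu(z_k)=e_2$. For nearby $z,z'\in\Gamma$ at distance $s$, we compare $p_z$ and $p_{z'}$ on $B_{2s}(z)$ through \eqref{exp}. This gives
\[
|c(z)-c(z')|+|\nu(z)-\nu(z')|+s^{-1}|(z'-z)\cdot\nu(z)|\leq Cs^\alpha.
\]
So, in a small square centred at $z_k$, each vertical segment meets $\Gamma$ at most once. By \eqref{exp} and Lemma \ref{comp}, $u>0$ near the top side of the square and $u=0$ near the bottom side. Hence each vertical segment meets $\Gamma$ exactly once, and $\Gamma$ is a $C^{1,\alpha}$ graph.

The bounds in \eqref{start} follow from \eqref{exp} and Lemma \ref{bounds}. If $x$ lies above $z\in\Gamma$, interpolation between these bounds and \eqref{exp} gives $\nabla(u-p_z)(x)=o(d^{1/2})$, uniformly in $z$. This proves the last claim.
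\endproof

Let $z$ satisfy \eqref{nondeg}, and choose $\theta$ with $1+\theta\geq\kappa$. By \eqref{sup}, $r^{-\theta}A_r(z)\to\infty$ as $r\to0$. So there are $r_k\to0$ with $A_{r_k}(z)=\av{\nabla u}_{z,r_k}$. With $a_k=A_{r_k}(z)$, Lemma \ref{comp} produces a limit $u_\infty\not\equiv0$.

Suppose that \eqref{half} holds as well. Along a subsequence, the rescaled contact sets converge locally in measure to a half-plane $\{x\cdot\nu<0\}$. Then $u_\infty=0$ in this half-plane and $\lambda_\infty=0$ outside it. By Lemma \ref{liou}, each component of $\nabla u_\infty$ is a multiple of $(x\cdot\nu)_+^{1/2}$, so $u_\infty$ is a half-plane solution. Thus Proposition \ref{prop2} applies with $z_k=z$. This proves Theorem \ref{teo1} with $C^{1,\alpha}$ in place of $C^\infty$.

\subsection{The strictly convex case}
We use the following case of \cite[Proposition 2.7]{FRS}, which builds on \cite{CRS}. Let $K$ be even and comparable to $|y|^{-3}$. Let $v\geq0$ be convex in $\R^2$, with $v(0)=|\nabla v(0)|=0$ and $\|\nabla v\|_{L^\infty(B_R)}\leq CR^\theta$ for $R\geq1$. If $L(v-v(\cdot-h))\leq0$ in $\{v>0\}$ for every $h$, then $v$ depends on one variable only.

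\begin{Lemma}\label{convex}
If the stiffness is strictly convex at $z$, every nonzero limit in Lemma \ref{comp} is a half-plane solution.
\end{Lemma}
\proof
Write $v=u_\infty$, $\mu=\lambda_\infty$ and $L=L_z$. Fix $h$, and let $w=2v-v(\cdot+h)-v(\cdot-h)$. Where $w>0$ we have $v>0$, so $Lw=-\mu(\cdot+h)-\mu(\cdot-h)\leq0$. Since $K>0$, it follows that $Lw_+\leq0$ in $\R^2$.

Suppose that $\av{w_+}_{0,R}\leq CR^a$ for large $R$, with $|a|<1$; this is true for $a=\theta$. Let $\eta_R$ be a cut-off at scale $R$. Caccioppoli's inequality gives $\|\eta_R^2w_+\|_{\dot H^{1/2}}\leq CR^{a+1/2}$. Now $-w$ is an average of translates of $\partial_h^2v$, so for large $R$
\[
\int\eta_R^2w_+^2=\int\eta_R^2w_+w\leq C\|\eta_R^2w_+\|_{\dot H^{1/2}}\|\eta_{4R}\nabla v\|_{\dot H^{1/2}}\leq CR^{a+\theta+1}.
\]
Thus $a$ can be replaced by $(a+\theta-1)/2$, and after finitely many steps $a<0$. The heat kernel of $L$ satisfies $0\leq k_t\leq Ct(t+|x|)^{-3}$, so $w_+\leq k_t*w_+\to0$ as $t\to\infty$. Hence $v$ is convex, and then $\|\nabla v\|_{L^\infty(B_R)}\leq CR^\theta$.

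If the convex set $\{v=0\}$ had empty interior, then $\mu=0$ and $L\nabla v=0$ in $\R^2$. So $\nabla v$ would be constant and $v\equiv0$. We can therefore apply the result quoted above, with the origin at an interior point of $\{v=0\}$. It gives $v=V(x\cdot\nu)$.

By \eqref{entire}, $\mu/m(\nu)$ and $V'$ are, up to sign, the real and imaginary parts of the boundary values of a holomorphic function in the upper half-plane. Their product vanishes, so the square of this function is real on the axis. As in Lemma \ref{liou} the square is a polynomial, of degree at most one because $\theta<1$. Degree zero would give $v\equiv0$. Hence $V'^2$ is the positive part of a nonconstant affine function, and $v$ is a half-plane solution.
\endproof

\begin{proof}[Proof of ``Theorem \ref{teo1} $\Rightarrow$ Theorem \ref{teo2}'']
If ii) fails at $z$, then \eqref{nondeg} holds and there is a nonzero blow-up limit. By Lemma \ref{convex} and Proposition \ref{prop2}, condition \eqref{half} holds, and Theorem \ref{teo1} gives i).

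Next we take $\theta=3/4$ and claim that $A_s(z)\leq Cs^{1/2}$ for all $z\in\Gamma$ and $s\leq1$. If not, there are $z_k,s_k$ with $M_k^2:=s_k^{-1/2}A_{s_k}(z_k)\to\infty$. Let $r_k\geq s_k$ be the largest radius with $A_{r_k}(z_k)=M_kr_k^\theta$. Then $r_k\to0$ and $A_{r_k}(z_k)=\av{\nabla u}_{z_k,r_k}$. The blow-up limit with $a_k=A_{r_k}(z_k)$ is therefore nonzero, and it is a half-plane solution by Lemma \ref{convex}. Now \eqref{growth} gives $M_k^2\leq CM_k$, a contradiction.

By the claim and Lemma \ref{bounds}, $|\nabla^lu|\leq C\,\mathrm{dist}(\cdot,\Gamma)^{3/2-l}$ in $\{u>0\}$ for $l=1,2$. Since $\nabla u=0$ a.e.\ in $\Lambda$, we conclude that $u\in C^{1,1/2}_\loc$.
\end{proof}

\section{A regularization scheme and higher regularity}\label{sec3}
In this section we complete the proof of Theorem \ref{teo1}. We place the origin at a point of $\Gamma$ near which \eqref{start} holds, with $g'(0)=0$. We extend $g$ to $\R$ with $|g'|\leq1$, and set $\Omega=\{x_2>g(x_1)\}$ and $U=\partial_2u$. Near the origin, $Pu=f$ in $\Omega$.

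\subsection{Weighted classes and commutators}
Let $\cS^a$ be the class of smooth functions $w$, defined on $\Omega\cap B_r$ for some $r>0$, such that
\[
|\nabla^lw|\leq C_{l,\epsilon}\,d^{a-l-\epsilon}\qquad\text{for all }l\geq0,\ \epsilon>0.
\]
For $\beta\leq1$ let $\cC^\beta=\{w:\nabla w\in\cS^{\beta-1}\}$. If $\beta\leq0$, then $\cC^\beta=\cS^\beta$. If $\beta>0$, then $\cC^\beta\subset\cS^0$ is an algebra, and its elements are H\"older continuous up to $\Gamma$ with every exponent less than $\beta$. By \eqref{start}, $\nabla u\in\cS^{1/2}$ and $1/U\in\cS^{-1/2}$.

We write $B(x)=B_{d(x)/4}(x)$. Suppose that $w$ belongs to some $\cS^b$. Interpolation on these balls shows that $w\in\cS^a$ as soon as $|w|\leq C_\epsilon d^{a-\epsilon}$ for all $\epsilon>0$. Likewise $w\in\cC^a$ as soon as $\operatorname{osc}_{B(x)}w\leq C_\epsilon d(x)^{a-\epsilon}$ for all $\epsilon>0$.

Before applying a pseudodifferential operator to such a function, we extend it by zero below $\Gamma$ and cut it off away from the origin. Near the origin, the result depends on the cut-off only through a smooth function. We write $\ad_b(T)=bT-Tb$.

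\begin{Lemma}\label{adlemma}
Let $n\geq0$, $T\in\Psi^n$ and $w\in\cS^a$ with $0\leq a<1$. Let $b_j\in\cC^{\beta_j}$ with $0<\beta_j\leq1$. Then
\[
\ad_{b_1}\cdots\ad_{b_n}(T)w\in\cC^\mu,\qquad\mu=a-\sum_{j=1}^n(1-\beta_j).
\]
In particular, operators in $\Psi^0$ map $\cS^a$ into $\cC^a$.
\end{Lemma}
\proof
We omit the arbitrarily small losses in the exponents. Fix $x_0\in\Omega$, and let $r=d(x_0)$. Let $\zeta$ be a cut-off at scale $r$, supported in $B(x_0)$ and equal to one on the concentric ball of half the radius.

For the part $\zeta w$, we replace each $b_j$ by $b_j-b_j(x_0)$, which does not change the commutators. On $B(x_0)$ the $l$-th derivatives of this function are $O(r^{\beta_j-l})$. Expanding the commutators and using \eqref{split}, we see that the $l$-th derivatives of this part at $x_0$ are $O(r^{\mu-l})$.

Near $x_0$, the remaining part equals
\[
\int\prod_{j}(b_j(x)-b_j(y))\,K_T(x,y)\,(1-\zeta(y))w(y)\,dy,
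\]
where $|\nabla_x^iK_T|\leq C_i|x-y|^{-2-n-i}$. Take $l\geq1$ derivatives. Suppose that $i$ of them fall on the kernel, and the others on the factors $b_j(x)$ with $j\in J$. Put $\beta_J=\sum_{j\in J}\beta_j$. The annulus $|y-x_0|\sim R\gtrsim r$ contributes at most
\[
Cr^{\beta_J-(l-i)}R^{\mu-\beta_J-i}.
\]
The exponent of $R$ is negative, because $\mu<1$ and $\mu<\beta_j$ for every $j$. Summing over dyadic $R$ gives $Cr^{\mu-l}$.
\endproof

By \eqref{comm} and Lemma \ref{adlemma},
\begin{equation}\label{PU}
P\partial_ju=\partial_jf-[\partial_j,P]u\in\cC^{1/2},\qquad j=1,2.
\end{equation}

\subsection{The regularization for quotient estimates}
The functions to be estimated are not known to lie in the energy space, nor to have a finite H\"older seminorm. We therefore regularize the seminorm and show that the regularized quantities are uniformly bounded, following the pattern of \cite[Section 2.2]{Vit}.

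\begin{Proposition}\label{prop3}
Let $0\leq\gamma\leq1/2$. If $v\in\cS^0$ and $Pv\in\cS^{\gamma-1/2}$, then $v/U\in\cC^\gamma$.
\end{Proposition}
\proof
Fix $\beta\in(-1/2,\gamma)$ with $\beta\neq0$. Let $\chi,\tilde\chi$ be cut-offs with small supports, with $\chi=1$ near the origin and $\tilde\chi=1$ near $\operatorname{supp}\chi$. Set $q=\chi v/U$ and $W=\tilde\chi U$. Since $[P,\chi]\in\Psi^0$, Lemma \ref{adlemma} and \eqref{PU} give
\[
|P(\chi v)|\leq Cd^{\beta-1/2},\qquad|PW|\leq C\qquad\text{in }\Omega,\text{ near }\operatorname{supp}\chi.
\]
For $\varepsilon\in(0,1)$ define
\[
\omega_\varepsilon(t)=t^\beta+\varepsilon t^{-2/3},\qquad M_\varepsilon=\sup_{x\in\Omega}\frac{\operatorname{osc}_{B(x)}q}{\omega_\varepsilon(d(x))}.
\]
Since $q\in\cS^{-1/2}$, each $M_\varepsilon$ is finite. It suffices to bound $M_\varepsilon$ uniformly. Indeed, this gives $\operatorname{osc}_{B(x)}q\leq Cd(x)^\beta$ for $\beta$ arbitrarily close to $\gamma$.

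Join $x,y\in\Omega$ by a chain of balls which rises vertically from both points to a height comparable to $R=d(x)+d(y)+|x-y|$. Summing the geometric series gives
\begin{equation}\label{chain}
|q(x)-q(y)|\leq CM_\varepsilon\big(\omega_\varepsilon(d(x))+\omega_\varepsilon(d(y))+\omega_\varepsilon(R)\big).
\end{equation}

\noindent{\bf Step 1: a contradicting sequence.} Suppose that $M_k=M_{\varepsilon_k}\to\infty$, and write $\omega_k=\omega_{\varepsilon_k}$. Choose $x_k$ at which the quotient defining $M_k$ is at least $M_k/2$. Then $r_k=d(x_k)\to0$, because $q$ is bounded away from $\Gamma$ and has compact support. Let $z_k=x_k-r_ke_2\in\Gamma$. Along a subsequence, $z_k\to z\in\operatorname{supp}\chi$.

\noindent{\bf Step 2: the rescaled functions.} Set $d_k=d(z_k+r_k\cdot)/r_k$, and
\[
Q_k=\frac{q(z_k+r_k\cdot)-q(x_k)}{M_k\omega_k(r_k)},\qquad W_k=\frac{W(z_k+r_k\cdot)}{W(x_k)},\qquad v_k=W_kQ_k.
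\]
Then $d_k\to\ell:=x_2-g'(z_1)x_1$ locally uniformly. By \eqref{start}, $W_k\to\ell_+^{1/2}$ and $0\leq W_k\leq C(d_k)_+^{1/2}$. Since $\omega_k(r_kt)/\omega_k(r_k)\leq t^\beta+t^{-2/3}$, inequality \eqref{chain} gives
\begin{equation}\label{vk}
|v_k|\leq C\big(d_k^{-1/6}+(1+|x|)^{1/2+\beta_+}\big)\quad\text{in }\{d_k>0\},
\end{equation}
and $v_k=0$ elsewhere. Moreover $\operatorname{osc}_{B_{1/4}(e_2)}Q_k\geq1/2$.

\noindent{\bf Step 3: their equations.} The function $v_k$ is a rescaling of $\chi v-q(x_k)W$. Applying \eqref{chain} with a fixed point $y$ outside $\operatorname{supp}q$, we get $|q(x_k)|\leq CM_k(1+\omega_k(r_k))$. Hence, on compact subsets of $\{\ell>0\}$,
\[
|P_{z_k,r_k}v_k|\leq C\,\frac{r_k^\beta+r_k^{1/2}|q(x_k)|}{M_k\omega_k(r_k)}\leq C\big(M_k^{-1}+r_k^{1/2-\beta}+r_k^{1/2}\big)\to0.
\]

\noindent{\bf Step 4: the limit and the Liouville theorem.} We have $1/2+\beta_+<1$. So \eqref{vk}, \eqref{split} and interior H\"older estimates show that a subsequence of $v_k$ converges to some $v_\infty$, locally uniformly in $\{\ell>0\}$ and in $L^1((1+|x|)^{-3}dx)$. The limit belongs to $L^2_\loc$, grows sublinearly and vanishes in $\{\ell<0\}$. By Step 3 and \eqref{freeze}, $L_zv_\infty=0$ in $\{\ell>0\}$. Lemma \ref{liou} gives $v_\infty=a_0\ell_+^{1/2}$. Thus $Q_k\to a_0$ uniformly on $B_{1/4}(e_2)$, which contradicts Step 2.
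\endproof

\subsection{Higher regularity along the level curves}
Define
\[
q_1=-\frac{\partial_1u}{U},\qquad X=\partial_1+q_1\partial_2,\qquad q_{k+1}=Xq_k.
\]
For small $t>0$, the level set $\{u=t\}$ is a graph $x_2=g_t(x_1)$ near the origin. The field $X$ is tangent to it, and
\begin{equation}\label{level}
g_t^{(k)}(x_1)=q_k(x_1,g_t(x_1)).
\end{equation}
By \eqref{PU} and Proposition \ref{prop3}, $q_1\in\cC^{1/2}$. The next lemma gives the equation for $Uq_k$.

\begin{Lemma}\label{identity}
Let $k\geq2$, and suppose that $q_1,\dots,q_{k-1}\in\cC^{1/2}$. Then, near the origin in $\Omega$, $P(Uq_k)$ is a finite sum of terms of the following types, with $h\in\cC^{1/2}$:
\begin{itemize}
\item[a)] $hq_k$, or $h\,T(Uq_k)$ with $T\in\Psi^0$;
\item[b)] $h$, or $h\ad_{q_{j_1}}\cdots\ad_{q_{j_n}}(T)U$ with $n\geq0$, $T\in\Psi^n$, all $j_i<k$, and $\sum_i j_i\leq k$.
\end{itemize}
\end{Lemma}
\proof
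Let $X^*w=\partial_1w+\partial_2(q_1w)$. Then $X^*U=0$, and so $X^*(bU)=UXb$ in $\Omega$. If $b\in\cC^{1/2}$, this identity holds across $\Gamma$ in the sense of distributions. Indeed, $bU$ and $q_1bU$ belong to $\cS^{1/2}$, so their extensions by zero are in $W^{1,1}$.

For an operator $Y$, put $\mathcal D(Y)=XY-YX^*$, so that $X(YU)=\mathcal D(Y)U$. Direct computation gives
\begin{equation}\label{rules}
\begin{gathered}
\mathcal D(\ad_bY)=\ad_{Xb}Y+\ad_b\mathcal D(Y),\\
\mathcal D(T)=[\partial_1,T]+q_1[\partial_2,T]+\ad_{q_1}(T\partial_2)\qquad\text{for }T\in\Psi^n.
\end{gathered}
\end{equation}
From \eqref{PU} and $\partial_1u=-q_1U$ we obtain
\begin{equation}\label{base}
\ad_{q_1}(P)U=Xf-[\partial_1,P]u-q_1[\partial_2,P]u.
\end{equation}
We use \eqref{comm} and the identity $T(q_1U)=q_1TU-\ad_{q_1}(T)U$. They show that the right hand side of \eqref{base} is a sum of terms $b$, $b\,TU$ and $b\ad_{q_1}(T)U$. Here $T\in\Psi^0$, and $b$ is a polynomial in $q_1$ with smooth coefficients.

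Now apply $X^{k-1}$ to \eqref{base}. By \eqref{rules}, each application of $X$ raises the sum of the indices inside the commutators by at most one. It raises the order of the operator only when it adds a commutator. The cut-offs contribute only polynomials in the $q_j$ with smooth coefficients. So every term not containing $q_k$ is of type b).

The function $q_k$ appears only when all $k-1$ derivatives fall on the same occurrence of $q_1$ in \eqref{base}. On the left this produces $q_kPU-P(Uq_k)$. On the right it produces terms of type a), because $TU$ and $\ad_{q_1}(T)U=q_1TU-T(q_1U)$ belong to $\cC^{1/2}$ for $T\in\Psi^0$. Since also $PU\in\cC^{1/2}$, the lemma follows.
\endproof

\begin{proof}[Proof of Theorem \ref{teo1}]
We show by induction that, for every $k\geq1$,
\begin{equation}\label{ind}
q_1,\dots,q_{k-1}\in\cC^1,\qquad q_k\in\cC^{1/2}.
\end{equation}
The case $k=1$ is known. Assume \eqref{ind} for some $k$.

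\noindent{\bf Step 1: the tangential derivative of $q_k$.} We have $q_{k+1}\in\cS^{-1/2}$, so $Uq_{k+1}\in\cS^0$. Apply Lemma \ref{identity} with $k+1$ in place of $k$. The terms of type a) lie in $\cS^{-1/2}$. In a term of type b), $q_k$ occurs at most twice inside the commutators, and the other entries are in $\cC^1$. By Lemma \ref{adlemma} these terms also lie in $\cS^{-1/2}$. Proposition \ref{prop3} with $\gamma=0$ gives $Xq_k=q_{k+1}\in\cS^0$.

\noindent{\bf Step 2: the normal derivative of $q_k$.} Take two points of $\Gamma$ at distance $R$. Move vertically from both to the level curve $\{u=R^3\}$, on which $d$ is comparable to $R^2$, and join them along this curve. The vertical segments change $q_k$ by $O(R^{1-\epsilon})$, because $q_k\in\cC^{1/2}$. By Step 1, so does the arc. Hence $q_k|_\Gamma$ is H\"older continuous with every exponent less than one, and its Whitney extension $\bar q$ belongs to $\cC^1$.

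Set $w=U(q_k-\bar q)\in\cS^1$. By Lemma \ref{adlemma} and \eqref{PU},
\[
P(U\bar q)=\bar q\,PU-\ad_{\bar q}(P)U\in\cC^{1/2}.
\]
Also $P(Uq_k)\in\cC^{1/2}$. For $k=1$ this is \eqref{PU}. For $k\geq2$ it follows from Lemmas \ref{identity} and \ref{adlemma}, since all entries of the commutators are in $\cC^1$. Thus $Pw\in\cC^{1/2}$, and by \eqref{comm}
\[
P\partial_2w=\partial_2Pw-[\partial_2,P]w\in\cS^{-1/2}.
\]
Since $\partial_2w\in\cS^0$, Proposition \ref{prop3} with $\gamma=0$ gives $\partial_2w\in\cS^{1/2}$. Integrating from $\Gamma$ we get $w\in\cS^{3/2}$. So $q_k-\bar q\in\cS^1$, and $q_k\in\cC^1$.

\noindent{\bf Step 3: the gain of one derivative.} We return to the equation for $Uq_{k+1}$. Now $q_{k+1}\in\cS^0$ and $q_1,\dots,q_k\in\cC^1$, so all its terms lie in $\cS^0$. Proposition \ref{prop3} with $\gamma=1/2$ gives $q_{k+1}\in\cC^{1/2}$. This closes the induction.

By \eqref{ind}, each $q_k$ is continuous up to $\Gamma$ near the origin. Letting $t\to0$ in \eqref{level}, we find that $g$ is of class $C^k$ near the origin, for every $k$. The origin was an arbitrary point of the arc given by Proposition \ref{prop2}. Hence this arc is $C^\infty$.
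\end{proof}

\end{document}
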